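\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand\Z{\mathbb{Z}}\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}\newcommand\C{\mathbb{C}}
\DeclareMathOperator\Ric{Ric}\DeclareMathOperator\Hess{Hess}
\DeclareMathOperator\tr{tr}\DeclareMathOperator\dv{div}
\DeclareMathOperator\vol{vol}\DeclareMathOperator\id{id}

\begin{document}

\title{Milnor's Conjecture in Dimensions Four and Five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a complete four-manifold of positive Ricci curvature whose fundamental group is not finitely generated. It follows that Milnor's conjecture holds only in dimensions at most three. The construction also realizes $\Q$ as the fundamental group of a complete aspherical five-manifold of positive Ricci curvature.
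\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a complete connected Riemannian manifold with $\Ric\ge0$. Its fundamental group obeys the following restrictions:
\begin{itemize}
\item Each finitely generated subgroup has \emph{polynomial growth} \cite{milnor}.
\item It is finitely generated if all of its \emph{abelian} subgroups are \cite{wilking}.
\item It is \emph{finitely generated} if $\dim M\le3$ \cite{cohn-vossen,liu,schoen-yau}.
\end{itemize}
In \cite{milnor}, Milnor conjectured that $\pi_1(M)$ is finitely generated in every dimension. Bru\`e, Naber, and Semola disproved this in dimension seven \cite{bns7} and then in dimension six \cite{bns6}, by realizing subgroups of $\Q/\Z$.

This leaves dimensions four and five, where to our knowledge the conjecture has remained open. It is known under additional hypotheses, such as small linear diameter growth \cite{sormani} or, in dimension four, Euclidean volume growth of the universal cover \cite{huang-huang}. Our aim is to prove Theorem \ref{main}, which shows that it fails in both dimensions. In dimension four we realize the group $\Z[\frac12]/\Z$. In dimension five we realize every subgroup of $\Q/\Z$ or of $\Q$ which is not finitely generated. All the metrics have $\Ric>0$.

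The four-manifold is an increasing union of compact manifolds $V_j$ with strictly convex boundary $S^2\times S^1$ and fundamental group $\Z/2^j$. To pass from $V_j$ to $V_{j+1}$, we insert two copies of $V_j$ into $D^3\times S^1$ and divide by a free involution which exchanges them. The new boundary is the mapping torus of a half turn of $S^2$. It must be changed back into a Riemannian product before the step can be repeated.

This change can be described in terms of Hoffman's work on toric symplectic stacks \cite{hoffman}. The two boundaries are foliated by circles, with leaf spaces $S^2/(\Z/2)$ and $S^2$. No family of orbifolds joins these. However, if one remembers the ineffective isotropy and lets the quasilattice move through irrational positions, they are joined by a family of toric stacks. We put a metric of positive Ricci curvature on the corresponding family of foliated manifolds. Only this explicit family is needed, and the proofs use no general theorem about stacks.

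The alternation between gluing copies and untwisting an action is due to \cite{bns7,bns6}. Our construction departs from theirs in three ways. First, the copies in those papers are arranged in a product with fiber $S^3$, whereas our fiber is a circle. A circle has no curvature of its own, so in that direction untwisting must be almost free of cost. We achieve this by first making the orbits of the rotation of $S^2$ much shorter than the circle.

Second, after untwisting the boundary is only barely convex, which makes it hard to insert copies at the next step. We solve this within the three-dimensional base, by stretching $S^2$ into a long thin spindle of the same area. This part adapts Perelman's necks and ambient space \cite{perelman}, with the slowly varying cross sections of Colding and Naber \cite{colding-naber}. The very first insertion resembles the surgeries of Sha and Yang \cite{sha-yang}.

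Finally, the groups in \cite{bns7,bns6} are torsion groups. In dimension five we can let the circle shrink toward infinity, as in the examples of Nabonnand \cite{nabonnand} and Wei \cite{wei}. This gives torsion-free groups and aspherical manifolds.

Section \ref{background} collects curvature formulas and a gluing theorem. Section \ref{suspensions} describes the boundaries and their leaf stacks, and Section \ref{model} introduces a family of metrics on spheres. The main theorem is stated in Section \ref{statement}. Its two building blocks are constructed in Sections \ref{branching} and \ref{deformation}, and they are assembled in Section \ref{assembly}.

\section{Background on Ricci curvature and gluing}
\label{background}

This section fixes our conventions and records the standard tools that we need.

\subsection*{Boundaries}

All boundaries are compact, and each is divided into an \emph{inner} part $\partial_-X$ and an \emph{outer} part $\partial_+X$. The unit normal $\mathbf n$ points into $X$ along $\partial_-X$ and out of $X$ along $\partial_+X$. The \emph{shape operator} is $A=\nabla\mathbf n$. Thus both boundary spheres of a Euclidean annulus have $A>0$.

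A boundary component is \emph{modeled on} $(Y,g_Y)$ if it is identified with $Y$ so that its metric is $R^2g_Y$ for a constant $R>0$. Its \emph{normalized shape operator} is $RA$. This does not change when $X$ is rescaled.

\subsection*{Cylinders}

For a metric $dr^2+g_r$ on $I\times Y$, the slices have $A=\frac12g_r^{-1}g_r'$. If $X$ is tangent to $Y$, then
\begin{equation}\label{cylinder}
\begin{split}
\Ric(\partial_r,\partial_r)&=-\tr A'-\tr A^2,\\
\Ric(\partial_r,X)&=(\dv A)(X)-X(\tr A),\\
\Ric(X,X)&=\Ric_{g_r}(X,X)-\langle(A'+(\tr A)A)X,X\rangle.
\end{split}
\end{equation}

\subsection*{Circle and torus fibers}

A warped product $g_N+k^2d\theta^2$ has positive Ricci curvature exactly when
\begin{equation}\label{warped}
\Ric_N-k^{-1}\Hess k>0\quad\text{and}\quad\Delta k<0.
\end{equation}
More generally, let $F>0$, $k>0$, and $\beta$ be functions on $(B,g_B)$, and consider
\[
g_B+F^2(d\varphi+\beta\,d\theta)^2+k^2d\theta^2.
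\]
Put $w=(F/k)\,d\beta$, $E_1=F^{-1}\partial_\varphi$, and $E_2=k^{-1}(\partial_\theta-\beta\partial_\varphi)$. Then $\Ric(TB,E_i)=0$, and
\begin{equation}\label{torus}
\begin{split}
\Ric|_{TB}&=\Ric_B-\frac{\Hess F}F-\frac{\Hess k}k-\frac12w\otimes w,\\
\Ric(E_1,E_1)&=-\frac{\Delta F}F-\frac{\langle dF,dk\rangle}{Fk}+\frac12|w|^2,\\
\Ric(E_2,E_2)&=-\frac{\Delta k}k-\frac{\langle dF,dk\rangle}{Fk}-\frac12|w|^2,\\
\Ric(E_1,E_2)&=-\frac1{2F^2}\dv(F^2w).
\end{split}
\end{equation}
All operators on the right are those of $g_B$.

\subsection*{Gluing}

The next theorem is due to Perelman \cite{perelman}. We include a proof because we need its equivariant form.

\begin{theorem}\label{gluing}
Let $X$ and $X'$ have $\Ric>0$, and let an isometry identify $Y=\partial_+X$ with $\partial_-X'$. Assume that $A_X>A_{X'}$ along $Y$. Then $X\cup_YX'$ has a smooth metric with $\Ric>0$ which agrees with the given metrics outside any prescribed neighborhood of $Y$. If a finite group acts by isometries on $X$ and $X'$, compatibly along $Y$, the new metric can be chosen invariant.
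\end{theorem}

\begin{proof}
In Fermi coordinates the glued metric is $dr^2+g_r$. The path $g_r$ is continuous and is smooth on each side of $r=0$. Its derivative jumps by $-2D$, where $D$ is the positive definite form associated to $A_X-A_{X'}$.

Let $\rho$ be a smooth even probability density, supported in $[-\eta,\eta]$ and nonincreasing on $[0,\eta]$. Put $q(r)=\int_{-\infty}^r\rho$, and note that $q(1-q)\le\eta\rho$. Let $\tilde g_r$ be the convolution of $g_r$ with $\rho$. For $|r|\le\eta$ we have, up to errors $O(\eta)$ in $C^2(Y)$,
\[
\tilde g=g_0,\qquad \tilde g'=qg'_++(1-q)g'_-,\qquad
\tilde g''=-2\rho D+qg''_++(1-q)g''_-,
\]
where the signs denote one-sided limits at $r=0$. The expressions \eqref{cylinder} are affine in $g''$ and at most quadratic in $g'$. So the Ricci tensor of $dr^2+\tilde g_r$ is
\[
q\Ric_++(1-q)\Ric_-+\rho\bigl((\tr D)\,dr^2+D\bigr)+O(\eta\rho)+O(\eta).
\]
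This is positive for small $\eta$. For $|r|\ge\eta$, the difference $\tilde g-g$ is $O(\eta)$ in $C^2$. We may therefore return to $g$ using a fixed cutoff function of $r$. All these operations commute with the group action.
\end{proof}

After rescaling $X'$, the theorem applies whenever the two boundaries have the same model and their normalized shape operators satisfy the inequality.

\section{Suspensions and toric stacks}
\label{suspensions}

Here we introduce the boundaries of our building blocks.

For $d\ge2$, let $(S^d,\sigma_0)$ be the unit sphere in $\R^{d-1}\times\C$. Write the last coordinate as $z=xe^{i\varphi}$ with $x\ge0$. On the set $x>0$ we have $\sigma_0=g_H+x^2d\varphi^2$, where $(H,g_H)$ is an open unit hemisphere of dimension $d-1$. The function $x$ is the height on $H$, so $\Hess_Hx=-xg_H$.

\begin{definition}
For $\alpha\in\R$ and $\ell>0$, the \emph{suspension} $Y(\alpha,\ell)$ is the quotient of $(S^d\times\R,\sigma_0+\ell^2d\theta^2)$ by the isometry which multiplies $z$ by $e^{i\alpha}$ and adds $1$ to $\theta$. Its tangent bundle is the orthogonal sum of a \emph{sphere part} and a \emph{line part}.
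\end{definition}

Put $S^1=\R/\Z$. Replacing $\varphi$ by $\varphi+\alpha\theta$ identifies $Y(\alpha,\ell)$ with $S^d\times S^1$, carrying the metric
\begin{equation}\label{suspension}
g_H+x^2(d\varphi+\alpha\,d\theta)^2+\ell^2d\theta^2.
\end{equation}

\begin{remark}\label{stacks}
Let $d=2$. The line part defines a foliation of $Y(\alpha,\ell)$. Its monodromy groupoid presents the stack $[S^2/\Z]$, where the generator rotates $S^2$ by $\alpha$. This is a compact toric symplectic stack in the sense of \cite{hoffman}, closely related to Prato's quasispheres \cite{prato}. Its moment polytope is an interval, and its quasilattice is
\[
\Z^2\to\R,\qquad(i,j)\mapsto2\pi i+\alpha j.
\]
Letting $\alpha$ vary gives a deformation as in \cite[Section 9]{hoffman}. At $\alpha=\pi$ and $\alpha=0$, the effective quotients are the orbifolds $S^2/(\Z/2)$ and $S^2$. In Section \ref{deformation} the parameter of this deformation becomes a radial coordinate.
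\end{remark}

\section{Thin spheres}
\label{model}

Both building blocks use one family of metrics, which shortens the orbits of $\partial_\varphi$. Fix $0<\kappa<\frac12$. For $m\ge0$, define
\[
\sigma_m=g_H+f_m(x)^2d\varphi^2,\qquad f_m(x)=x(1+mx^2)^{-\kappa}.
\]
The difference $\sigma_m-\sigma_0$ is a smooth function of $(m,x^2)$ times the square of the smooth form $x^2d\varphi$. So $\sigma_m$ is a smooth family of metrics on $S^d$. Set
\[
p=\frac{mx^2}{1+mx^2}\in[0,1),\qquad
P=\kappa p\bigl(3-2(1+\kappa)p\bigr)\ge0,\qquad \xi=\frac{dx}x.
\]
Using $m\partial_mp=p(1-p)$ and $x\partial_xp=2p(1-p)$, we find for $f=f_m$ that
\begin{equation}\label{derivatives}
\frac{\partial_xf}f=\frac{1-2\kappa p}x,\quad
\frac{\partial_x^2f}f=-\frac{2P}{x^2},\quad
\frac{m\partial_mf}f=-\kappa p,\quad
\frac{m\partial_m\partial_xf}f=-\frac Px.
\end{equation}
In particular,
\begin{equation}\label{hessian}
-f^{-1}\Hess_Hf=(1-2\kappa p)g_H+2P\,\xi\otimes\xi.
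\end{equation}

\begin{lemma}\label{thin}
The metrics $\sigma_m$ have the following properties.
\begin{enumerate}
\item Their sectional curvature is at least $1-2\kappa$.
\item For $m>0$ we have $f_m\le m^{-\kappa}$. The ratio $v(m)=\vol\sigma_m/\vol\sigma_0$ decreases to $0$ as $m\to\infty$.
\item Let $o\in S^{d+1}$ be a point with $z=0$, and let $s$ be the round distance from $o$. For $0<s<\pi/2$, the metric $\sigma_m$ of $S^{d+1}$ has the polar form
\[
ds^2+(\sin^2s)\,\sigma_{m\sin^2s}.
\]
The level sets of $s$ satisfy $(1-2\kappa)\cot s\le A\le\cot s$.
\end{enumerate}
\end{lemma}

\begin{proof}
The curvature operator of the warped product $\sigma_m$ is block diagonal. It is the identity on $\Lambda^2TH$, and it is given by \eqref{hessian} on $TH\wedge\partial_\varphi$. This proves (1). For (2), note that $f_m$ decreases in $m$ and that $f_m\le m^{-\kappa}x^{1-2\kappa}$.

For (3), write points as $(\cos s)o+(\sin s)\omega$, with $\omega$ in the unit sphere of $o^\perp\cong\R^{d-1}\times\C$. The polar form follows from $f_m(x\sin s)=(\sin s)f_{m\sin^2s}(x)$. By \eqref{derivatives}, the principal curvatures are $\cot s$ and $(1-2\kappa p)\cot s$.
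\end{proof}

\section{Counterexamples}
\label{statement}

We can now formulate the main result and reduce it to two extension theorems, which occupy the rest of the paper.

\begin{definition}
A \emph{compact stage} is a compact connected oriented manifold $V^{d+2}$ with $\Ric>0$, such that $\partial V=\partial_+V$ is modeled on some $Y(0,\ell)$, its shape operator is positive, and $\pi_1(\partial V)\to\pi_1(V)$ is onto.

A \emph{conical end} is $[r_0,\infty)\times S^3\times S^1$ with a metric $dr^2+h(r)^2\sigma_0+k(r)^2d\theta^2$, where $\inf h'>0$ and $hk'/k\to0$ as $r\to\infty$. An \emph{open stage} is an oriented five-manifold $V$ with $\Ric>0$ which is the union of a compact set and a conical end, such that the inclusion of the factor $S^1$ is a homotopy equivalence. Deleting the set $r>R$ gives the \emph{truncation} $V_{\le R}$.
\end{definition}

\begin{theorem}\label{main}
In each of the following cases there is a complete connected oriented Riemannian manifold $M$, without boundary, with $\Ric>0$ and $\pi_1(M)\cong\Gamma$.
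\begin{enumerate}
\item $\dim M=4$ and $\Gamma=\Z[\frac12]/\Z$.
\item $\dim M=5$ and $\Gamma$ is any infinite subgroup of $\Q/\Z$.
\item $\dim M=5$ and $\Gamma$ is any noncyclic subgroup of $\Q$. In this case $M$ can be chosen aspherical.
\end{enumerate}
None of these groups is finitely generated.
\end{theorem}

\begin{proof}
Each $\Gamma$ is the union of a chain of cyclic groups $\Gamma_0\subset\Gamma_1\subset\cdots$ with finite indices $n_j=[\Gamma_{j+1}:\Gamma_j]\ge2$. Hence it is not finitely generated. We take $\Gamma_0=0$ in (1) and (2), and $\Gamma_0\cong\Z$ in (3). In (1) we take all $n_j=2$.

Put $d=2$ in (1) and $d=3$ in (2). Let $V_0=D^2\times S^d$, with the metric
\[
ds^2+4\pi^2\sin^2s\,d\theta^2+\bigl(1+\eta(1-\cos s)\bigr)^2\sigma_0,\qquad 0\le s\le\pi/4.
\]
For $\eta=0$ this is a product with $\Ric>0$. For small $\eta>0$ it is a simply connected compact stage. Theorem \ref{extendcompact} gives compact stages $V_0\subset V_1\subset\cdots$ whose fundamental groups form the chain $(\Gamma_j)$, with $V_j$ at distance at least $1$ from $\partial V_{j+1}$. At each step we change the old metric only in a collar of width less than $\frac12$. The metrics then stabilize on compact subsets of $M=\bigcup V_j$. A divergent curve crosses infinitely many disjoint regions of width at least $\frac12$, so $M$ is complete. Also $\pi_1(M)=\varinjlim\pi_1(V_j)\cong\Gamma$.

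For (3), Theorem \ref{extendopen} gives open stages $V_j$, truncations $K_j\subset V_j$, and isometric embeddings $K_j\to V_{j+1}$ which multiply $\pi_1\cong\Z$ by $n_j$. We choose $K_{j+1}$ to contain the $1$-neighborhood of $K_j$. Then $M=\bigcup K_j$ is complete and $\pi_1(M)\cong\Gamma$. Every $K_j$ is homotopy equivalent to a circle, so the higher homotopy groups of $M$ vanish.
\end{proof}

\section{Branching}
\label{branching}

In this section we build the block which enlarges the fundamental group. Call a pair $(d,n)$ \emph{allowed} if $(d,n)=(2,2)$, or if $d=3$ and $n\ge2$. We begin with a version of the slow variation argument of \cite{colding-naber}.

\begin{lemma}\label{slow}
Let $0<\lambda'<\lambda$. Let $(g_u)_{u\in[0,1]}$ be a smooth path of metrics of equal volume on $S^d$, with $\Ric_{g_u}>(d-1)\lambda^2g_u$. Then $[0,1]\times S^d$ has a metric with $\Ric>0$ whose inner and outer boundaries are modeled on $g_0$ and $g_1$, with normalized shape operators strictly between $\lambda'$ and $\lambda$. If a finite group preserves every $g_u$, the construction is equivariant.
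\end{lemma}

\begin{proof}
We first apply Moser's argument. Let $\psi_u$ be the solution of $\Delta_{g_u}\psi_u=\frac12\tr_{g_u}\partial_ug_u$ with mean zero. After pulling back by the flow of $-\nabla\psi_u$, which is equivariant, we may assume that all $g_u$ have the same volume form. We also reparametrize so that the path is constant near its ends.

Fix $\eta>0$ with $\lambda(1-2\eta)>\lambda'$. For $L\ge1$, consider
\[
dr^2+h^2g_{u(r)},\qquad u(r)=\frac{\log r}L,\qquad h=\lambda r(1-\eta u(r)),\qquad 1\le r\le e^L.
\]
Then $\lambda'<h'<\lambda$ and $-h''/h\ge\eta/(Lr^2)$. The slices have $A=(h'/h)\id+S$, where
\[
\tr S=0,\qquad |S|\le\frac C{Lr},\qquad |S'|+|\dv S|\le\frac C{Lr^2}.
\]
Here and below, $c,C>0$ are independent of $L$. For a unit vector $X$ tangent to a slice, \eqref{cylinder} gives
\[
r^2\Ric(\partial_r,\partial_r)\ge\frac\eta L-\frac C{L^2},\quad
r^2|\Ric(\partial_r,X)|\le\frac CL,\quad
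r^2\Ric(X,X)\ge c-\frac CL.
\]
The last inequality uses $\Ric_{g_u}>(d-1)\lambda^2g_u$ and $h'<\lambda$. The product of the diagonal bounds has order $L^{-1}$, while the square of the mixed bound has order $L^{-2}$. So $\Ric>0$ for large $L$. At both ends $S=0$, and the normalized shape operator is $h'$.
\end{proof}

\begin{theorem}\label{pants}
Let $(d,n)$ be allowed and let $\nu>0$. There is a manifold $N$ with $\Ric>0$, diffeomorphic to $D^{d+1}$ with $n$ open balls removed, and an orientation preserving isometry $\gamma$ of order $n$, with the following properties.
\begin{enumerate}
\item The inner boundary consists of $n$ unit round spheres with $A<\nu$. They are permuted cyclically by $\gamma$.
\item The outer boundary is a round sphere with $A>0$. In suitable orthogonal coordinates, $\gamma$ acts on it by $z\mapsto e^{2\pi i/n}z$.
\end{enumerate}
\end{theorem}

\begin{proof}
We remove balls from a ball in a thin sphere, and then attach cylinders which make the boundary round.

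Fix $o\in S^{d+1}\subset\R^d\times\C$ with $z=0$. If $d=3$, let $\gamma$ rotate $\R^3$ by $2\pi/n$ about the axis through $o$. If $d=2$, let $\gamma$ reflect $\R^2$ in the line through $o$ and conjugate $z$. In both cases $\gamma$ preserves every $\sigma_m$, and it acts on $o^\perp$ as a rotation by $2\pi/n$ in one plane.

Choose a point with $z=0$ at round distance $\pi/6$ from $o$. Its orbit has $n$ points. Choose $s_0<\pi/6$ so small that the closed round balls of radius $s_0$ about them are disjoint. Let $N_0$ be the closed round ball of radius $s_1=\pi/3$ about $o$, with the interiors of these balls removed. Choose $\kappa$ and $\lambda$ with
\[
\cos s_0<\lambda<\sqrt{1-2\kappa}.
\]
Finally, choose $m$ so large that $m_0=m\sin^2s_0$ satisfies $v(m_0)^{1/d}<\nu$, where $v$ is the volume ratio for $S^d$. Give $N_0$ the metric $\sigma_m$. By Lemma \ref{thin}, it has $\Ric>0$, and each small boundary sphere is modeled on $\sigma_{m_0}$ with normalized shape operator at most $\cos s_0$.

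Consider the path of metrics of equal volume
\[
g_u=\left(\frac{v(m_0)}{v(um_0)}\right)^{2/d}\sigma_{um_0}.
\]
The scale factor is at most $1$, so $\Ric_{g_u}\ge(d-1)(1-2\kappa)g_u$. Apply Lemma \ref{slow} with $\lambda'=\cos s_0$. By Theorem \ref{gluing}, we can attach the outer boundaries of $n$ copies of the resulting cylinder to the small spheres, equivariantly. The new inner boundary components are modeled on $g_0=v(m_0)^{2/d}\sigma_0$, with normalized shape operator less than $1$. After rescaling so that they are unit spheres, they have $A<v(m_0)^{1/d}<\nu$.

The large sphere is modeled on $\sigma_{m_1}$, where $m_1=m\sin^2s_1$. Its normalized shape operator is at least $(1-2\kappa)\cos s_1$. Rescale the metrics $\sigma_{(1-u)m_1}$ to have the volume of $\sigma_{m_1}$. They have positive Ricci curvature, so Lemma \ref{slow} applies to them with some new $\lambda<(1-2\kappa)\cos s_1$. Attaching this cylinder equivariantly gives (2).
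\end{proof}

\begin{remark}
For $d=1$ and $n=2$, the Gauss--Bonnet theorem rules out such an $N$ when $\nu\le\frac12$. This is one reason why the construction does not extend to dimension three.
\end{remark}

Let $W$ be the quotient of $N\times\R$ by the free action of $\Z$ generated by $(q,\theta)\mapsto(\gamma q,\theta+1/n)$. It is compact and orientable. Since $N$ is simply connected, $\pi_1(W)=\Z$. Both $\partial_-W$ and $\partial_+W$ are connected. Their fundamental groups map isomorphically onto $n\Z$ and $\Z$, respectively.

\begin{lemma}\label{block}
Fix $N$ as in Theorem \ref{pants}, a sign $\pm$, and $\delta>0$. There is $\delta'>0$ such that, for every $\ell>0$, the manifold $W$ has a metric with $\Ric>0$ and the following properties.
\begin{enumerate}
\item The inner boundary is isometric to $Y(0,\ell)$. The outer boundary is modeled on $Y(2\pi/n,\ell')$ for some $\ell'>0$.
\item The normalized shape operators preserve the sphere and line parts. On the sphere part they agree with those of $N$. On the line part they take values in $\pm[\delta',\delta]$.
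\end{enumerate}
\end{lemma}

\begin{proof}
Let $u_0$ be the harmonic function on $N$ which is $0$ on $\partial_-N$ and $1$ on $\partial_+N$. Let $u_1$ solve $\Delta u_1=1$ with zero boundary values. Both are $\gamma$-invariant. By the Hopf lemma, $\mathbf n(u_0)>0$ on all of $\partial N$. Fix $c>0$ with $c|\mathbf n(u_1)|<\mathbf n(u_0)$ there, and put
\[
k=\ell(1\pm\eta u_0-\eta cu_1).
\]
Then $\Delta k<0$. By \eqref{warped}, the metric $g_N+k^2d\theta^2$ has $\Ric>0$ for all small $\eta>0$, independently of $\ell$. It descends to $W$.

The function $k$ is constant on $\partial_-N$ and on $\partial_+N$. The stabilizer of a component of $\partial_-N\times\R$ is generated by $\theta\mapsto\theta+1$. Together with Theorem \ref{pants}, this gives (1). On the line part the shape operator is $\mathbf n(k)/k$. It has the prescribed sign, is independent of $\ell$, and tends to zero with $\eta$. This gives (2).
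\end{proof}

\section{Deformation to a product}
\label{deformation}

This section realizes the deformation of Remark \ref{stacks} with positive Ricci curvature. The four-dimensional example uses only the first part of the theorem.

\begin{theorem}\label{untwist}
Let $\nu>0$.
\begin{enumerate}
\item Let $d\in\{2,3\}$. For all $\alpha\in\R$ and $\ell,L>0$, there is a metric with $\Ric>0$ on $[0,1]\times S^d\times S^1$ whose boundary components are at distance at least $L$. The inner boundary is isometric to $Y(\alpha,\ell)$ and has $A<\nu$. The outer boundary is modeled on some $Y(0,\ell')$ and has $A>0$.
\item Let $d=3$. There is $\delta>0$ such that, for all $\alpha$ and $\ell$, there is a metric with $\Ric>0$ on $[0,\infty)\times S^3\times S^1$ with a conical end. Its inner boundary is isometric to $Y(\alpha,\ell)$. The shape operator is a constant less than $\nu$ on the sphere part, and a constant less than $-\delta$ on the line part.
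\end{enumerate}
\end{theorem}

\begin{proof}
We first bound the Ricci curvature from below while the rotation angle is held fixed and the sphere is made thin. We then change the angle at a radius where the orbits of $\partial_\varphi$ are very short compared with the circle, and afterwards make the sphere round again.

Use the following constants in the two parts of the theorem:
\[
\begin{array}{c|cccc}
&\kappa&a&b&\tau_+\\ \hline
(1)&1/8&1/8&1/8&1\\
(2)&3/8&2/3&-1/100&2
\end{array}
\]
In both rows,
\begin{equation}\label{exponent}
a-\kappa\tau_+-b<0.
\end{equation}
Let $m(r)\ge0$ and $\beta(r)$ be smooth functions of $r\ge1$, and let $0<\epsilon\le\frac12$. Put
\[
h=\epsilon r^a,\qquad k=\epsilon\ell r^b,\qquad F=hf_{m(r)}(x),
\]
and consider
\begin{equation}\label{neck}
g=dr^2+h^2g_H+F^2(d\varphi+\beta\,d\theta)^2+k^2d\theta^2.
\end{equation}
This is a smooth metric on $[1,\infty)\times S^d\times S^1$. Indeed, it is obtained from $dr^2+h^2\sigma_m+k^2d\theta^2$ by the smooth bundle automorphism $\id+\beta\,d\theta\otimes\partial_\varphi$. It has the form considered in \eqref{torus}, with $g_B=dr^2+h^2g_H$.

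A dot will denote $r\partial_r$. Where $m>0$, put $\tau=\dot m/m$. We call $m$ \emph{admissible} if at each point where $m>0$ at least one of the following holds:
\begin{equation}\label{admissible}
\text{(i)}\ \ -1\le\tau\le\tau_+\ \text{ and }\ |\dot\tau|\le\tfrac14;
\qquad
\text{(ii)}\ \ m(|\tau|+\tau^2+|\dot\tau|)\le\tfrac14.
\end{equation}

\begin{lemma}\label{estimate}
There is an absolute constant $\epsilon_0>0$ such that, if $\epsilon\le\epsilon_0$, $m$ is admissible, and $\beta$ is constant, then $\Ric\ge g/(500r^2)$.
\end{lemma}

\begin{proof}
By continuity it suffices to work where $x>0$ and where either $m>0$ or $m$ vanishes identically nearby. In the latter case the formulas below hold with $p=P=\tau=0$.

By \eqref{derivatives}, the function $y=\dot F/F$ satisfies
\[
y=a-\kappa p\tau,\qquad \dot y=-\kappa p\dot\tau-\kappa p(1-p)\tau^2.
\]
Since $p\le\min(1,m)$, either condition in \eqref{admissible} gives $-1\le p\tau\le\tau_+$ and an absolute bound on $\dot y$. Below, $C$ and the implied constants are absolute.

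Let $X$ be tangent to $H$. On $B$ we have
\begin{align*}
\Hess F(\partial_r,X)&=X(\partial_rF)-(h'/h)X(F),\\
\Hess F(X,X)&=\Hess_HF(X,X)+(h'/h)(\partial_rF)|X|^2,
\end{align*}
where $|X|^2=h^2g_H(X,X)$. Substituting \eqref{derivatives} and \eqref{hessian} into \eqref{torus} gives
\begin{align*}
r^2\Ric(\partial_r,\partial_r)&=(d-1)a(1-a)+y(1-y)-\dot y+b(1-b),\\
\Ric(\partial_r,X)&=r^{-1}\tau P\,\xi(X),\\
\Ric(X,X)&=2P\xi(X)^2+\bigl((d-1-2\kappa p)h^{-2}+O(r^{-2})\bigr)|X|^2.
\end{align*}
For $Z=t\partial_r+X$, we complete the square and obtain
\begin{equation}\label{square}
\Ric(Z,Z)\ge\frac{Jt^2}{r^2}+2P\left(\xi(X)+\frac{\tau t}{2r}\right)^2
+\left(\frac1{4h^2}-\frac C{r^2}\right)|X|^2,
\end{equation}
where $J=r^2\Ric(\partial_r,\partial_r)-\frac12P\tau^2$. Now
\begin{align*}
y(1-y)&=a(1-a)-\kappa p\tau(1-2a)-\kappa^2p^2\tau^2,\\
-\dot y-\tfrac12P\tau^2&=\kappa p\dot\tau-\tfrac12\kappa p\tau^2+\kappa^2p^2\tau^2.
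\end{align*}
The terms quadratic in $p$ cancel, so
\[
J=d\,a(1-a)+b(1-b)-\kappa p\left((1-2a)\tau+\tfrac12\tau^2-\dot\tau\right).
\]
On $[-1,\tau_+]$, the maximum of $(1-2a)\tau+\frac12\tau^2$ is $\frac54$ in row (1) and $\frac43$ in row (2). Under condition (i) we therefore have, respectively,
\[
J\ge\frac{21}{64}-\frac18\cdot\frac32=\frac9{64},\qquad
J\ge\frac23-\frac{101}{10000}-\frac38\cdot\frac{19}{12}>\frac1{20}.
\]
Under condition (ii), the subtracted term in $J$ is at most $\kappa/4$, so the same bounds hold.

For the torus directions, \eqref{torus} and \eqref{hessian} give $\Ric(E_1,E_2)=0$ and
\begin{equation}\label{vertical}
\Ric(E_1,E_1)\ge\frac1{4h^2}-\frac C{r^2},\qquad
r^2\Ric(E_2,E_2)=b\bigl(1-b-(d-1)a-y\bigr).
\end{equation}
In row (1) we have $y\le\frac14$, and the last expression is at least $\frac3{64}$. In row (2) we have $y\ge-\frac1{12}$, and it is at least $\frac1{100}(\frac14-\frac1{100})>\frac1{500}$. Finally, $h\le\epsilon r$, so $1/(4h^2)-C/r^2\ge1/r^2$ for small $\epsilon$. The lemma follows from \eqref{square} and \eqref{vertical}.
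\end{proof}

Fix $\epsilon<\min(\epsilon_0,\nu,\frac12)$. Let $\chi\colon\R\to[0,1]$ be smooth, equal to $1$ on a neighborhood of $(-\infty,1]$ and to $0$ on $[2,\infty)$. We choose $m$ and $\beta$ in three steps.

First, take $\beta=\alpha$ and $m=\mu r^{\tau_+}(1-\chi(r))^2$. For any function of the form $m=\mu\zeta^2$ with $\mu$ constant,
\begin{equation}\label{cutoff}
m\tau=2\mu\zeta\dot\zeta,\qquad m\tau^2=4\mu\dot\zeta^2,\qquad
m\dot\tau=2\mu(\zeta\ddot\zeta-\dot\zeta^2).
\end{equation}
So condition (ii) holds on $[1,2]$ if $\mu>0$ is small. Fix such a $\mu$. For $r\ge2$ we have $\tau=\tau_+$, and condition (i) holds.

Second, let $r_1\ge2$ and change $\beta$ to $\alpha\chi(r/r_1)$. Let $\eta$ be the supremum of $F/k$ over the region $r_1\le r\le2r_1$. Lemma \ref{thin} gives
\[
F/k\le\ell^{-1}\mu^{-\kappa}r^{a-\kappa\tau_+-b}\qquad(r\ge2),
\]
so $\eta\to0$ as $r_1\to\infty$, by \eqref{exponent}. The form $w=(F/k)\beta'\,dr$ is radial, and $\dot F/F$, $\dot h/h$, and $\dot k/k$ are bounded. Hence
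\[
|w|\le C\eta/r,\qquad |F^{-2}\dv(F^2w)|\le C\eta/r^2,
\]
with $C$ independent of $r_1$. In \eqref{torus}, the function $\beta$ enters only through these terms. By Lemma \ref{estimate}, we can therefore fix $r_1$ so large that $\Ric\ge g/(1000r^2)$.

Third, we modify $m$ beyond $2r_1$, where $\beta=0$. Decrease $\tau$ from $\tau_+$ to $-1$ with $|\dot\tau|\le\frac14$, and then keep it constant. Eventually $m=\mu'/r$ for some constant $\mu'$. Multiply $m$ by $\chi(r/r_2)^2$, where $r_2$ is large. On $[r_2,2r_2]$ the three quantities in \eqref{cutoff} are $O(1/r_2)$, so condition (ii) holds there. Thus $m$ remains admissible, and it vanishes for $r\ge2r_2$.

The metric \eqref{neck} now has $\Ric>0$ everywhere. By \eqref{suspension}, its boundary is modeled on $Y(\alpha,\ell)$, with scale $\epsilon$. The normalized shape operator is $\epsilon a$ on the sphere part and $\epsilon b$ on the line part. For $r\ge2r_2$ the metric is $dr^2+h^2\sigma_0+k^2d\theta^2$. In row (1), both $h'$ and $k'$ are positive. Truncating at a large radius and rescaling lengths by $1/\epsilon$ proves (1).

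For (2), take $\delta=\epsilon/200$. It remains to make the end conical. For $0<c\le1$ and $r\ge2r_2$, define
\[
u=(1+cr^{1/3})^{-1},\qquad h_c=\epsilon(r^{2/3}+cr),\qquad
\frac{rk_c'}{k_c}=bu,\qquad k_c(2r_2)=k(2r_2).
\]
Then $\epsilon c<h_c'<1$, $rh_c'/h_c\ge\frac23$, and $h_ck_c'/k_c\to0$. Moreover,
\[
-\frac{r^2h_c''}{h_c}=\frac29u,\qquad
\frac{r^2k_c''}{k_c}=|b|u\left(1+\frac{1-u}3+|b|u\right)\le\frac32|b|u.
\]
The Ricci eigenvalues of $dr^2+h_c^2\sigma_0+k_c^2d\theta^2$ are
\[
-\frac{3h_c''}{h_c}-\frac{k_c''}{k_c},\qquad
\frac{2(1-h_c'^2)}{h_c^2}-\frac{h_c''}{h_c}-\frac{h_c'k_c'}{h_ck_c},\qquad
-\frac{k_c''}{k_c}-\frac{3h_c'k_c'}{h_ck_c}.
\]
They are all positive by the preceding bounds. As $c\to0$, the pair $(h_c,k_c)$ converges smoothly to $(h,k)$ on $[2r_2,4r_2]$. For small $c$ we can therefore pass from $(h,k)$ to $(h_c,k_c)$ on this interval by a cutoff, keeping $\Ric>0$. Rescaling lengths by $1/\epsilon$ proves (2).
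\end{proof}

\section{Existence and extension of stages}
\label{assembly}

We finish by proving the two theorems used in Section \ref{statement}. In each gluing, only the newly attached piece is rescaled.

\begin{theorem}\label{extendcompact}
Let $(d,n)$ be allowed, and let $V^{d+2}$ be a compact stage with $\pi_1(V)\cong\Z/q$. Then $V$ is contained in a compact stage $V'$, whose metric agrees with that of $V$ outside any prescribed collar of $\partial V$. The distance from $V$ to $\partial V'$ is at least $1$, and the inclusion induces the injection
\[
\Z/q\to\Z/nq\cong\pi_1(V'),\qquad 1\mapsto n.
\]
\end{theorem}

\begin{proof}
Let $\partial V$ be modeled on $Y(0,\ell)$, with normalized shape operator greater than some $\nu>0$. Take $N$ from Theorem \ref{pants} for this $\nu$. Take $W$ from Lemma \ref{block}, with the sign $+$ and $\delta=\nu$. The inner boundary of $W$ has $A\le\nu$, so Theorem \ref{gluing} attaches $W$ to $V$.

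The outer boundary of $W$ is modeled on $Y(2\pi/n,\ell')$, with normalized shape operator greater than some $\nu'>0$. Attach the cylinder given by Theorem \ref{untwist}(1) for $\nu'$, with $L$ large enough that its length after rescaling exceeds $2$. The result $V'$ has $\Ric>0$, and its boundary is modeled on some $Y(0,\ell'')$ and has $A>0$. The distance bound holds if the smoothing collars are thin.

Let $t$ generate $\pi_1(W)$. A generator of $\pi_1(\partial V)$ maps to $t^n$ in $\pi_1(W)$ and to a generator of $\pi_1(V)$. Van Kampen's theorem gives $\pi_1(V')=\langle t\mid t^{nq}\rangle$, together with the stated injection. The class $t$ is represented in $\partial V'$, so $V'$ is a compact stage.
\end{proof}

\begin{theorem}\label{extendopen}
Open stages exist. If $V$ is an open stage and $n\ge2$, then every sufficiently large truncation of $V$ embeds isometrically in an open stage $V'$, inducing multiplication by $n$ on $\pi_1\cong\Z$.
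\end{theorem}

\begin{proof}
Let $D^4$ be a ball of radius $\pi/4$ in the unit four-sphere, and let $s$ be the distance from its center. Give $D^4\times S^1$ the warped product metric with $k=1+\eta\cos s$. By \eqref{warped}, it has $\Ric>0$ for small $\eta>0$. Its normalized shape operator is $\cos(\pi/4)$ on the sphere part and $O(\eta)$ on the line part. For small $\eta$ we can attach the end given by Theorem \ref{untwist}(2) with $\nu=\frac12$ and $\alpha=0$. This produces an open stage.

Now let $V$ be given, and put $\nu=\inf h'$ on its conical end. Take $N$ from Theorem \ref{pants} with $d=3$. Let $\nu'>0$ be a lower bound for the normalized shape operator of $\partial_+N$. Let $\delta$ be given by Theorem \ref{untwist}(2) for $\nu'$, and let $\delta'$ be given by Lemma \ref{block} for this $\delta$ and the sign $-$. None of these constants depends on the length $\ell$.

For every large $R$ we have $(hk'/k)(R)>-\delta'$. The boundary of $V_{\le R}$ is modeled on $Y(0,\ell)$ with $\ell=k(R)/h(R)$. Its normalized shape operator is at least $\nu$ on the sphere part and greater than $-\delta'$ on the line part. So Theorem \ref{gluing} attaches $W$ to it. On $\partial_+W$ the corresponding lower bounds are $\nu'$ and $-\delta$, so we can then attach the end from Theorem \ref{untwist}(2). Call the result $V'$. We may leave the metric on $V_{\le R-1}$ unchanged.

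By van Kampen's theorem, $\pi_1(V')=\pi_1(W)=\Z$, and $\pi_1(V_{\le R})$ maps isomorphically onto $n\Z$. The universal cover of $V_{\le R}\cup W$ is obtained from $N\times\R$ by attaching a contractible space along each of the $n$ inner boundary components. It is thus homotopy equivalent to $N$ with its inner spheres coned off, which is a ball. Hence the circle in the conical end is homotopy equivalent to $V'$ by inclusion, and $V'$ is an open stage.
\end{proof}

This completes the proof of Theorem \ref{main}. Taking products of the four-dimensional example with round spheres of dimension at least two, and recalling the results in dimensions two and three \cite{cohn-vossen,liu}, we obtain the following.

\begin{corollary}
Milnor's conjecture holds in dimension $n$ if and only if $n\le3$. In every dimension $n\ge4$ it fails even for manifolds of positive Ricci curvature.
\end{corollary}

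\begin{thebibliography}{99}

\bibitem{bns7}
E.~Bru\`e, A.~Naber, and D.~Semola, \emph{Fundamental groups and the Milnor conjecture}, Ann. of Math. (2) \textbf{201} (2025), 225--289.

\bibitem{bns6}
E.~Bru\`e, A.~Naber, and D.~Semola, \emph{Six dimensional counterexample to the Milnor conjecture}, eprint, 2023, arXiv:2311.12155.

\bibitem{cohn-vossen}
S.~Cohn-Vossen, \emph{K\"urzeste Wege und Totalkr\"ummung auf Fl\"achen}, Compositio Math. \textbf{2} (1935), 69--133.

\bibitem{colding-naber}
T.~H. Colding and A.~Naber, \emph{Characterization of tangent cones of noncollapsed limits with lower Ricci bounds and applications}, Geom. Funct. Anal. \textbf{23} (2013), 134--148.

\bibitem{hoffman}
B.~Hoffman, \emph{Toric symplectic stacks}, Adv. Math. \textbf{368} (2020), 107135.

\bibitem{huang-huang}
H.~Huang and X.-T. Huang, \emph{Nonnegative Ricci curvature, Euclidean volume growth, and the fundamental groups of open $4$-manifolds}, eprint, 2025.

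\bibitem{liu}
G.~Liu, \emph{$3$-manifolds with nonnegative Ricci curvature}, Invent. Math. \textbf{193} (2013), 367--375.

\bibitem{milnor}
J.~Milnor, \emph{A note on curvature and fundamental group}, J. Differential Geom. \textbf{2} (1968), 1--7.

\bibitem{nabonnand}
P.~Nabonnand, \emph{Sur les vari\'et\'es riemanniennes compl\`etes \`a courbure de Ricci positive}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{291} (1980), A591--A593.

\bibitem{perelman}
G.~Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, Comparison geometry, Math. Sci. Res. Inst. Publ., vol.~30, Cambridge University Press, 1997, pp.~157--163.

\bibitem{prato}
E.~Prato, \emph{Simple non-rational convex polytopes via symplectic geometry}, Topology \textbf{40} (2001), 961--975.

\bibitem{schoen-yau}
R.~Schoen and S.-T. Yau, \emph{Complete three-dimensional manifolds with positive Ricci curvature and scalar curvature}, Seminar on Differential Geometry, Ann. of Math. Stud., vol.~102, Princeton University Press, 1982, pp.~209--228.

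\bibitem{sha-yang}
J.-P. Sha and D.~Yang, \emph{Positive Ricci curvature on the connected sums of $S^n\times S^m$}, J. Differential Geom. \textbf{33} (1991), 127--137.

\bibitem{sormani}
C.~Sormani, \emph{Nonnegative Ricci curvature, small linear diameter growth and finite generation of fundamental groups}, J. Differential Geom. \textbf{54} (2000), 547--559.

\bibitem{wei}
G.~Wei, \emph{Examples of complete manifolds of positive Ricci curvature with nilpotent isometry groups}, Bull. Amer. Math. Soc. (N.S.) \textbf{19} (1988), 311--313.

\bibitem{wilking}
B.~Wilking, \emph{On fundamental groups of manifolds of nonnegative curvature}, Differential Geom. Appl. \textbf{13} (2000), 129--165.

\end{thebibliography}

\end{document}
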